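\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand\C{{\mathbb{C}}}
\newcommand\CP{{\mathbb{CP}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\eps{{\varepsilon}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Poi{\operatorname{Poisson}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The non-backtracking spectrum of a sparse random graph fills an annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-backtracking matrix of an Erd\H{o}s--R\'enyi graph of mean degree $d>1$ has one eigenvalue near $d$, and its other eigenvalues have modulus at most $\sqrt d+o(1)$. We determine where these other eigenvalues accumulate: the spectrum converges in probability, in the Hausdorff metric, to $\{0,d\}\cup\{1\le |z|\le\sqrt d\}$. The same annulus appears for the stochastic block model. The proof constructs bounded rank perturbations that create many eigenvalues in a prescribed disk, but that change the law of the graph by a negligible amount.
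\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the location of the \emph{non-backtracking eigenvalues} of a random graph of bounded mean degree. We first define the matrix and the graph.

\begin{definition}[Non-backtracking matrix]
Let $G$ be a finite simple graph. Its \emph{non-backtracking matrix} $B_G$ is indexed by the oriented edges of $G$. The entry in row $(x,y)$ and column $(x',y')$ is $1$ if $x'=y$ and $y'\neq x$, and is $0$ otherwise. We list the eigenvalues $\lambda_1(B_G),\lambda_2(B_G),\ldots$ with algebraic multiplicity, by decreasing modulus.
\end{definition}

\begin{definition}[Sparse block model]
Fix $d>1$, positive numbers $\pi_1,\ldots,\pi_q$ with sum $1$, and a symmetric matrix $(c_{ab})_{1\le a,b\le q}$ with positive entries such that $\sum_b c_{ab}\pi_b=d$ for every $a$. The \emph{sparse block model} $G_n$ has $n$ vertices, of which $\pi_an+O(n^{1-\alpha})$ have \emph{type} $a$, for some fixed $\alpha>0$. Two vertices of types $a,b$ are joined with probability $c_{ab}/n$, independently for different pairs. The case $q=1$ is the Erd\H{o}s--R\'enyi graph $G(n,d/n)$.
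\end{definition}

Let $\mu_1=d,\mu_2,\ldots,\mu_r$ be those eigenvalues of the matrix $(c_{ab}\pi_b)$ whose modulus exceeds $\sqrt d$. The following result was predicted by Krzakala et al.\ \cite{krz} and proved by Bordenave, Lelarge and Massouli\'e.

\begin{theorem}[Outliers]\label{blm}\cite[Theorems 3 and 4]{blm}
With probability $1-o(1)$, the $r$ largest eigenvalues of $B_{G_n}$ are $\mu_1+o(1),\ldots,\mu_r+o(1)$ in some order, and all the others have modulus at most $\sqrt d+o(1)$.
\end{theorem}

This leaves open which parts of the disk $|z|\le\sqrt d$ are occupied. For Erd\H{o}s--R\'enyi graphs it was conjectured in \cite{blm} that $|\lambda_2(B_{G_n})|\ge\sqrt d-o(1)$, and the eigenvalue density inside the disk was studied by the non-rigorous cavity method in \cite{skz}. If the mean degree grows quickly enough with $n$, then the bulk of the spectrum concentrates on the boundary circle \cite{ww}, \cite{cz}. Our main result shows that the picture for fixed $d$ is different.

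\begin{theorem}[The annulus is filled]\label{fill}
Let $G_n$ be a sparse block model, and let $\Omega\subset\C$ be an open set that meets the annulus $\{1\le|z|\le\sqrt d\}$. Then the number of eigenvalues of $B_{G_n}$ in $\Omega$ tends to infinity in probability.
\end{theorem}

Together with Theorem \ref{blm}, this identifies the limit of the spectrum.

\begin{theorem}[Limiting spectrum]\label{haus}
The spectrum of $B_{G_n}$ converges in probability, in the Hausdorff metric, to
$$ \{0\}\cup\{z\in\C:1\le|z|\le\sqrt d\}\cup\{\mu_1,\ldots,\mu_r\}. $$
\end{theorem}

\begin{proof}
With probability $1-o(1)$ the graph has a leaf, which gives $B_{G_n}$ a zero row. By Theorems \ref{blm} and \ref{fill} and the compactness of the annulus, it remains to recall why no graph has an eigenvalue with $0<|z|<1$ (cf.\ \cite{ks}). Removing a leaf or an isolated vertex does not change the traces of the positive powers of $B_G$, and so does not change its non-zero eigenvalues. We may therefore assume that all degrees are at least $2$. In that case the singular values of $B_G$ are $1$ and the numbers $\deg(x)-1$, so none is less than $1$.
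\end{proof}

\begin{corollary}\label{ab}
For each fixed $k>r$, $|\lambda_k(B_{G_n})|$ converges to $\sqrt d$ in probability.
\end{corollary}

\begin{remark}
Corollary \ref{ab} contains the conjecture of \cite{blm}. We recall, but have not been able to verify, a 2026 preprint of McKenzie that proves this conjecture for each fixed $k$ by estimating the determinant of the Bethe Hessian at real points. We therefore claim no priority for the corollary. The new assertion is that eigenvalues accumulate at \emph{every} point of the circle $|z|=\sqrt d$ and of the annulus inside it. For recent work on the spectral edge of sparse directed graphs, see \cite{cz2}, \cite{bz}.
\end{remark}

\begin{remark}
Real eigenvalues near the points $d/\mu_i$, isolated inside the disk, were observed numerically in \cite{dct}. Their existence was proved in \cite{cz} when the mean degree grows faster than $\log n$. Theorem \ref{fill} shows that for fixed $d$ such an eigenvalue cannot stay at a positive distance from the rest of the spectrum. It does not decide whether a real eigenvalue is present there.
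\end{remark}

We prove Theorem \ref{fill} in Section \ref{fill-sec}. The underlying idea comes from Tao's work \cite{tao} on outliers of iid matrices. There, the identity
\begin{equation}\label{syl}
\det(I+XY)=\det(I+YX)
\end{equation}
turns the eigenvalues created by a bounded rank perturbation into the zeroes of a determinant of bounded size, built from resolvent entries. It is also shown there that a large perturbation of this kind can create many eigenvalues. We apply this mechanism to a matrix that has not been perturbed. Attaching a fixed forest to $G_n$ is a bounded rank perturbation, but it is statistically undetectable, because $G_n$ already contains many copies of that forest. So any eigenvalues that a forest can be relied on to create must be present already.

In the region of interest we have no bound on the resolvent entries, and the proof is arranged so as not to need one. In Section \ref{inst-sec} we show that for $1<|z|<\sqrt d$ these entries cannot be close to their values outside the disk. This is a rigorous form of the instability of the trivial cavity solution found in \cite{skz}. In Section \ref{hub-sec} we deduce that vertices of very large degree behave like a Dirichlet boundary, up to an error of rank one. A forest suspended from such vertices then has an explicit resolvent. In Section \ref{fill-sec} we choose the forest so that this resolvent changes abruptly across a given circle, and a normal families argument shows that this forces many eigenvalues.

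\begin{remark}
Our argument gives no rate of growth in Theorem \ref{fill}. In particular, we do not prove that $\Omega$ contains a positive proportion of the eigenvalues, or that the empirical spectral distribution converges.
\end{remark}

\subsection{Notation}

Unless stated otherwise, $o(1)$ denotes a quantity that tends to zero as $n\to\infty$ with all other parameters fixed. We write $X\ll Y$ or $X=O(Y)$ for $|X|\le CY$, where $C$ does not depend on $n$. The coordinate vector of a vertex $x$ is $e_x$, and $R[S]$ is the principal submatrix of $R$ on an index set $S$. Transposes are taken without complex conjugation.

\section{Attaching a forest}\label{forest-sec}

It is convenient to use the variable $t=1/z$, with $0<|t|<1$, and the polynomial
$$ f_G(t):=\det(I-tB_G), $$
whose zeroes are the reciprocals of the non-zero eigenvalues. For $|w|<1$ and vertices $x,y$, set
$$ \tau(w):=\frac{w^2}{1-w^2},\qquad \Theta_w(x,y):=\tau(w)(e_xe_x^T+e_ye_y^T)-\frac{w}{1-w^2}(e_xe_y^T+e_ye_x^T). $$
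In the coordinates $x,y$, the matrix $I+\Theta_w(x,y)$ is the inverse of $\left(\begin{smallmatrix}1&w\\w&1\end{smallmatrix}\right)$. The Ihara--Bass formula \cite{bass} can be written as
\begin{equation}\label{ihara}
f_G(t)=(1-t^2)^{|E(G)|}\det M_G(t),\qquad M_G(t):=I+\sum_{\{x,y\}\in E(G)}\Theta_t(x,y).
\end{equation}
Up to a scalar factor, $M_G$ is the matrix known as the Bethe Hessian. We call $R:=M_G(t)^{-1}$ the \emph{Green matrix}.

A \emph{defect} at a vertex $x$ is the addition of $\tau(t)$ to the entry $(M_G)_{xx}$. To \emph{ground} a vertex is to delete its row and column from $M_G$. This is the same as deleting the vertex from $G$ and placing a defect at each of its neighbours.

With or without defects, each principal minor of $M_G$ is a rational function of $t$ with rational coefficients, equal to $1$ at $t=0$. Hence it is non-zero when $t$ is transcendental. For such $t$ all the Schur complements below are defined, and $R[S]^{-1}$ is the Schur complement of $M_G$ onto $S$.

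For a tree one checks directly that
\begin{equation}\label{tree}
R_{xy}=t^{\dist(x,y)},\qquad f_G(t)=1.
\end{equation}
Apply this to a path of length $\ell$ from $x$ to $y$. Eliminating its interior vertices by a Schur complement replaces the path by the single term $\Theta_{t^\ell}(x,y)$, and the eliminated block has determinant $(1-t^{2\ell})(1-t^2)^{-\ell}$. This leads to our version of the eigenvalue criterion of \cite[Lemma 2.1]{tao}.

\begin{lemma}[Determinant criterion]\label{crit}
Let $p=(p_1,\ldots,p_6)$ be distinct, pairwise non-adjacent vertices of $G$. There is a polynomial $P_G(t;s_1,s_2,s_3)$, of degree at most $2$ in each $s_j$ and with coefficients holomorphic in $|t|<1$, that has the following properties.
\begin{enumerate}
\item[(i)] If $G'$ is obtained by joining $p_{2j-1}$ to $p_{2j}$ by a new path of length $\ell_j$ for $j=1,2,3$, then $f_{G'}(t)=P_G(t;t^{\ell_1},t^{\ell_2},t^{\ell_3})$.
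\item[(ii)] If $t$ is transcendental, then
$$ P_G(t;s)=f_G(t)\det\big(I-W(s)(R[p]-I)\big),\qquad W(s):=\bigoplus_{j=1}^3\begin{pmatrix}0&s_j\\ s_j&0\end{pmatrix}. $$
\end{enumerate}
\end{lemma}

\begin{proof}
For $|s_j|<1$ define
$$ P_G(t;s):=(1-t^2)^{|E(G)|}\prod_{j=1}^3(1-s_j^2)\ \det\Big(M_G(t)+\sum_{j=1}^3\Theta_{s_j}(p_{2j-1},p_{2j})\Big). $$
This function is holomorphic, and (i) follows from \eqref{ihara} and the preceding paragraph. The matrix added to $M_G$ is supported on $p$, where it equals $(I+W)^{-1}-I$. By \eqref{syl}, the last determinant is $\det M_G\cdot\det(I+((I+W)^{-1}-I)R[p])$. Multiplying by $\det(I+W)=\prod_j(1-s_j^2)$ gives (ii). Thus $P_G$ is a polynomial in $s$ of the stated degrees for a dense set of $t$, and so for all $t$.
\end{proof}

Next, let $F$ be a finite forest whose vertices have types. Suppose that some of its leaves are designated as \emph{terminals}, no two of which are adjacent. We form $G_n\oplus F$ by identifying the terminals with distinct, uniformly random vertices of $G_n$ of the corresponding types. The other vertices of $F$ are new.

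\begin{lemma}[Forests are undetectable]\label{tv}
Let $G_n^+$ be the block model, with the same edge probabilities, whose vertices are those of $G_n$ and the non-terminal vertices of $F$. Then the isomorphism classes of $G_n\oplus F$ and $G_n^+$ are within $o(1)$ in total variation. This remains true if boundedly many vertices are first removed from the model $G_n$.
\end{lemma}

\begin{proof}
Call a type-preserving injection $V(F)\to V(G_n^+)$ an \emph{occurrence} if the edges of $G_n^+$ that meet the images of the non-terminal vertices are exactly the images of the edges of $F$. Let $X$ count the occurrences. All injections are equally likely to be occurrences, and conditioning on one of them leaves the other edges independent. So, up to isomorphism, $G_n\oplus F$ has the law of $G_n^+$ weighted by $X/\E X$.

If $F$ has $k$ components, then $\E X$ is comparable to $n^{|V(F)|-|E(F)|}=n^k$. Pairs of injections with disjoint images contribute $(1+o(1))(\E X)^2$ to $\E X^2$. If two occurrences overlap, their union has at most $2k-1$ components, so such pairs contribute $O(n^{2k-1})$. Hence $X/\E X\to1$ in $L^2$, and the claim follows.
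\end{proof}

We may apply the lemma both to $F$ and to the edgeless graph on its non-terminal vertices. It follows that \emph{$G_n\oplus F$ is within $o(1)$ of $G_n$ with boundedly many isolated vertices appended}. Isolated vertices affect neither $f_G$ nor the Green matrix at other vertices. By averaging, the same conclusion holds if $F$ is random with a law independent of $n$, and if the terminals are sent to independent uniform vertices of $G_n$. From now on we attach forests in this way, and give all their new vertices type $1$. We ignore the event, of probability $o(1)$, that two randomly chosen vertices coincide.

\section{Instability}\label{inst-sec}

In this section and the next, $t$ is a fixed transcendental number with
$$ d^{-1/2}<|t|<1. $$
We shall use two Littlewood--Offord inequalities. The first is due to Erd\H{o}s \cite{erdos}, and the second to Meka, Nguyen and Vu \cite{mnv}. The complex versions stated here follow from the real ones by taking real or imaginary parts.

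\begin{theorem}[Anti-concentration]\label{lo}
Let $\Pi$ be a multilinear polynomial with complex coefficients in independent uniform signs $\xi_1,\xi_2,\ldots$, and let $A\ge u>0$.
\begin{enumerate}
\item[(i)] If $\Pi$ has degree one, and at least $k$ of the $\xi_a$ have coefficients of modulus at least $u$, then $\P(|\Pi|\le A)\ll(A/u)k^{-1/2}$.
\item[(ii)] If $\Pi$ has degree two, and there are $k$ disjoint pairs $\{a,b\}$ for which $\xi_a\xi_b$ has a coefficient of modulus at least $u$, then $\P(|\Pi|\le A)\ll(A/u)k^{-1/10}$.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

To apply this to a sum over a Poisson process, we generate the process from one of twice the intensity, keeping each point according to a fair sign.

Formula \eqref{tree} suggests that the Green matrix of $G_n$, restricted to a few random vertices, might be close to the identity. Call a Green matrix \emph{$\eta$-trivial} if $|R_{xx}-1|\le\eta$ for all but $\eta n$ vertices $x$, and $|R_{xy}|\le\eta$ for all but $\eta n^2$ ordered pairs $x\ne y$. In our range of $t$ this is unlikely.

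\begin{proposition}[Instability]\label{inst}
For every $\eps>0$ there is $\eta>0$ with the following property. Fix any $N\ge0$, and let $R$ be the Green matrix of $G_n$ with defects at $N$ independent uniform vertices. Then $\P(R\text{ is $\eta$-trivial})\le\eps+o(1)$.
\end{proposition}

\begin{proof}
We shall choose parameters $k,\beta,h,\rho,\eta$ in this order, independently of $N$. Let $o,y,x_1',\ldots,x_k'$ be independent uniform vertices, and let $v':=Re_y$. By symmetry, the event
$$ \mathcal E:=\{|v'(o)|>|v'(x_j')|\text{ for all }1\le j\le k\} $$
has probability at most $1/(k+1)$. It is therefore enough to prove that
\begin{equation}\label{win}
\P(\mathcal E)\ge c\,\P(R\text{ is $\eta$-trivial})-o(1)
\end{equation}
with $c>0$ depending only on the model, since we can then take $k>1/(c\eps)$.

Reveal the ball $T$ of radius $h-1$ about $o$, and let $Z$ be the number of vertices at distance exactly $h-1$. With probability $1-o(1)$ the ball is a tree, and its generation sizes converge in law to those of a $\Poi(d)$ branching process. By the Paley--Zygmund inequality there is $c_0=c_0(d)>0$ such that, with probability at least $c_0$, $T$ is a tree with $Z\ge d^{h-1}/2$ and $|T|\le\rho$. Here $\rho$ is large in terms of $h$. We condition on such a $T$.

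The graph $G^-:=G_n-T$ is again a block model. We may assume that it contains $y$, the $x'_j$ and all the defects. Let $R^-$ be its Green matrix. By Lemma \ref{tv}, $R^-$ is $\eta$-trivial with probability at least $\P(R\text{ is $\eta$-trivial})-o(1)$. Since $d>1$, the graph $G^-$ has a component with at least $c_1n$ vertices with probability $1-o(1)$, where $c_1>0$ depends only on the model \cite{bjr}. Condition on $G^-$, the defects and $y$, assuming that $R^-$ is $\eta$-trivial and that $y$ lies in this component. To obtain \eqref{win} with $c=c_0c_1/4$, it suffices to show that $\mathcal E$ now has conditional probability at least $1/4$.

Put $v:=R^-e_y$. If $x$ is connected to $y$, then $v(x)$ is a rational function of $t$ whose lowest order term is $t^{\dist(x,y)}$ times the number of geodesics from $x$ to $y$. As $t$ is transcendental, $v(x)\ne0$. Let $\beta:=\min(c_1/2,1/(100k))$, and let $\sigma$ be the $\lceil\beta n\rceil$-th largest of the numbers $|v(x)|$. Then $\sigma>0$.

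The edges from $T$ to $G^-$ have not yet been revealed. Up to $o(1)$ in total variation, their endpoints $x_1,\ldots,x_J$ are distinct and form a Poisson process on $V(G^-)$, whose intensity at each vertex is comparable to $Z/n$. Let $S:=\sum_iv(x_i)$. We consider four events.

(a) \emph{$|S|\ge\frac12\max_i|v(x_i)|$.} This has probability at least $e^{-1}-o(1)$. Indeed, we can represent the values $v(x_i)$ as $\phi(u)$, where $u$ runs over a Poisson process of unit rate on an interval $[0,\Lambda]$ and $|\phi|$ is non-increasing. For large $h$ we have $\Lambda\ge1$. Condition on the contribution $S'$ of the points in $(1,\Lambda]$. If $|S'|\ge|\phi(1)|/2$, then (a) holds whenever $[0,1]$ contains no point. Otherwise it holds whenever $[0,1]$ contains exactly one point. Each of these events has probability $e^{-1}$.

(b) \emph{$|t|^h|S|\ge4\sigma$.} The points with $|v(x_i)|\ge\sigma$ have total intensity $\gg\beta d^h$. By Theorem \ref{lo}(i), (b) fails with probability $O(|t|^{-h}(\beta d^h)^{-1/2})$, with a constant depending only on the model. Since $d|t|^2>1$, this is less than $1/100$ for large $h$.

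(c) \emph{$|v(x_j')|\le\sigma$ for all $j$.} This fails with probability at most $k\beta+o(1)\le 1/100+o(1)$.

(d) \emph{$J\le C\rho$, and all entries of $R^--I$ indexed by the $x_i$ and $x'_j$ have modulus at most $\eta$.} By Markov's inequality and $\eta$-triviality, this fails with probability at most $1/100$, provided that the constant $C$ is large and $\eta$ is small in terms of $k$ and $\rho$.

So all four events hold with probability at least $1/4$. We show that they imply $\mathcal E$. Let $\mathcal T$ be the tree formed by $T$ and its edges to $\mathbf x=(x_1,\ldots,x_J)$, and let $D:=(t^{\dist_{\mathcal T}(x_i,x_j)})_{i,j}$. By \eqref{tree}, eliminating $T$ adds $D^{-1}-I$ to the matrix of $G^-$ in the coordinates $\mathbf x$. Hence on $G^-$ we have
\begin{equation}\label{res}
v'=v-R^-_{\cdot,\mathbf x}(D^{-1}-I)v'_{\mathbf x}.
\end{equation}
Restricting to $\mathbf x$ and using (d) and (a), we get $D^{-1}v'_{\mathbf x}=v_{\mathbf x}+O(\eta|S|)$. There are only finitely many possibilities for $\mathcal T$, so the implied constant depends only on the model, $t$, $h$ and $\rho$. The vector $M_{\mathcal T}v'$ vanishes on $T$ and equals $D^{-1}v'_{\mathbf x}$ on $\mathbf x$. Thus \eqref{tree} and \eqref{res} give, respectively,
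$$ v'(o)=t^hS+O(\eta|S|),\qquad v'(x_j')=v(x_j')+O(\eta|S|). $$
For small $\eta$, (b) and (c) now yield $|v'(o)|\ge\frac34|t|^h|S|$ and $|v'(x_j')|\le\frac12|t|^h|S|$, with $S\neq0$. This is the event $\mathcal E$.
\end{proof}

\section{Large degree}\label{hub-sec}

A \emph{hub of size $m$} is a new vertex joined to $\Poi(m)$ independent uniform vertices of $G_n$. We now show that hubs behave as though they were grounded, provided that one much larger hub really is grounded. The argument may fail at a few exceptional sizes, so we average over the rapidly increasing sequence
$$ m_1:=2,\qquad m_{j+1}:=(2m_j)^{300}. $$

\begin{proposition}[Hubs are almost grounded]\label{hubs}
Fix $k\ge1$ and $\eps>0$. Choose $m$ uniformly from $\{m_1,\ldots,m_J\}$. Attach hubs $o_1,\ldots,o_k$ of size $m$ to $G_n$, and place defects at $\Poi(\lambda)$ independent uniform vertices of $G_n$. Then the Green matrix $R$ of the result satisfies
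$$ \lim_{J\to\infty}\limsup_{\lambda\to\infty}\limsup_{n\to\infty}\P\Big(\max_{a,b}|R_{o_ao_b}|>\eps\Big)=0. $$
\end{proposition}

We first reduce to a statement about one hub.

\begin{lemma}\label{one}
With $m$ and the defects as above, attach a single hub $o$ of size $\mu$, where $\mu=m$ or $\mu=2m$, and put $Y:=1/R_{oo}$. Then for each $A\ge1$,
$$ \lim_{J\to\infty}\limsup_{\lambda\to\infty}\limsup_{n\to\infty}\P(|Y|\le A)=0. $$
\end{lemma}

Assume this for the moment. By Lemma \ref{tv}, the presence of further hubs changes the law of $Y$ by $o(1)$. So in Proposition \ref{hubs} all the diagonal entries $R_{o_ao_a}$ have modulus at most $\eps/2$, with probability tending to one in the iterated limit. Now identify $o_a$ with $o_b$. This produces a hub of size $2m$, whose value of $Y$ is
$$ \begin{pmatrix}1&1\end{pmatrix}R[o_a,o_b]^{-1}\begin{pmatrix}1\\1\end{pmatrix}-1=\frac{R_{o_ao_a}+R_{o_bo_b}-2R_{o_ao_b}}{R_{o_ao_a}R_{o_bo_b}-R_{o_ao_b}^2}-1. $$
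If the diagonal entries are at most $\eps/2$ in modulus and $|R_{o_ao_b}|>\eps$, then this has modulus at most $1+4/\eps$. A second application of Lemma \ref{one} proves the proposition.

\begin{proof}[Proof of Lemma \ref{one}]
Ground $o$, so that its neighbours become defects too. Let $x_1,\ldots,x_N$ be all the defects, listed in random order, and let $H\subset\{1,\ldots,N\}$ index the neighbours of $o$. Let $\tilde R$ be the Green matrix of $G_n$ with all $N$ defects. The Schur complement formula at $o$ reads
\begin{equation}\label{quad}
Y=1-\sum_{i,j\in H}Q_{ij},\qquad Q:=\tau(t)\Big(\frac{\tilde R[x_1,\ldots,x_N]}{1-t^2}-I\Big).
\end{equation}
The matrix $Q$ does not depend on which of the defects are neighbours of $o$. Moreover, shifting a $\Poi(\lambda)$ variable by a fixed amount changes its law negligibly as $\lambda\to\infty$. Up to errors that vanish in that limit, we may therefore assume that $N$ has law $\Poi(\lambda)$, and that $H$ consists of $\Poi(\mu)$ independent uniform samples from $\{1,\ldots,N\}$, all distinct. In particular, the law of $Q$ no longer depends on $m$.

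Let $\kappa$ be the largest $u\in[0,1]$ such that $|Q_{ij}|\ge u$ for at least $uN^2$ ordered pairs $i\ne j$. Fix $\eps>0$. We claim that there is $\delta>0$ such that, for each sufficiently large fixed $N$, with probability at least $1-4\eps-o(1)$,
\begin{equation}\label{alt}
\kappa\ge\delta,\qquad\text{or}\qquad |Q_{ii}|\ge\delta\text{ for at least }\delta N\text{ indices }i.
\end{equation}

To see this, take $\eta$ from Proposition \ref{inst}, and choose an even number $l$ with $(1-\eta/2)^{l/2}\le\eps$. Let $\mathbf x$ consist of $l$ of the $N$ defects, chosen at random, and let $R'$ be the Green matrix with only the other $N-l$ defects present. The vertices $\mathbf x$ are uniform and independent of $R'$. Splitting them into $l/2$ pairs, we see from Proposition \ref{inst} that all entries of $R'[\mathbf x]-I$ are at most $\eta$ in modulus with probability at most $2\eps+o(1)$. On the other hand,
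$$ R'[\mathbf x]^{-1}=\tilde R[\mathbf x]^{-1}-\tau(t)I,\qquad \frac1{1-t^2}-\tau(t)=1. $$
By continuity there is $\eta'>0$, depending only on $\eta,l,t$, such that if all entries of the corresponding $l\times l$ block of $Q$ are at most $\eta'$ in modulus, then all entries of $R'[\mathbf x]-I$ are at most $\eta$ in modulus. By Markov's inequality, with probability at least $1-4\eps-o(1)$, at least half of the principal $l\times l$ blocks of $Q$ have an entry of modulus greater than $\eta'$. The union bound then gives \eqref{alt} with $\delta:=\min(\eta',1/(8l^2))$.

The intervals $[(2m_j)^{-3},m_j^{-1/100})$ are disjoint, and $m$ is independent of $Q$. So $\kappa$ lies in the interval associated with $m$ with probability at most $1/J$. Also $m\to\infty$ in probability as $J\to\infty$. We may therefore condition on $Q$ and $m$, assuming that \eqref{alt} holds, that $\kappa$ is outside this interval, and that $m$ is large in terms of $\delta$ and $A$. It remains to show that the conditional probability of $|Y|\le A$ tends to zero as $m\to\infty$, uniformly in $Q$.

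Suppose first that $\kappa\ge u:=m^{-1/100}$. Generate $H$ from $\Poi(2\mu)$ samples and fair signs, and group the samples into consecutive pairs. With probability tending to one, at least $\mu u/4$ of these pairs $(i,j)$ have $|Q_{ij}|\ge u$. By \eqref{quad}, $Y$ is a quadratic polynomial in the signs, and each such pair gives a monomial with coefficient $-Q_{ij}/2$. Theorem \ref{lo}(ii) bounds the probability of $|Y|\le A$ by $O(Au^{-1}(mu)^{-1/10})$, which tends to zero.

Suppose instead that $\kappa<(2m)^{-3}\le\mu^{-3}$. The expected number of pairs $i\ne j$ in $H$ with $|Q_{ij}|\ge\mu^{-3}$ is at most $1/\mu$. So, with probability tending to one, the off-diagonal terms in \eqref{quad} contribute at most $|H|^2\mu^{-3}\le1$. Since $\kappa<\delta$, the second alternative in \eqref{alt} holds. By Theorem \ref{lo}(i), the probability that $|1-\sum_{i\in H}Q_{ii}|\le A+1$ is $O(A\delta^{-1}(\delta m)^{-1/2})$, which also tends to zero.

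The iterated limit in the lemma is thus at most $4\eps$, and $\eps$ was arbitrary.
\end{proof}

\section{Filling the annulus}\label{fill-sec}

\subsection{A normal families lemma}

Proposition \ref{hubs} only gives information at individual values of $t$, and such information does not by itself produce zeroes. We shall upgrade it to locally uniform convergence with the help of two classical facts.

The first is the Picard theorem of Fujimoto and Green \cite{fuj}, \cite{green}: a holomorphic map $\C\to\CP^D$ that omits $2D+1$ hyperplanes in general position is constant. The second is Zalcman's lemma \cite{zal}, in the form for projective space \cite{ak}. If a family of holomorphic maps from a disk $U$ to $\CP^D$ is not normal, then there are members $g_\nu$, points $t_\nu\to t_*\in U$ and positive numbers $\rho_\nu\to0$ such that $g_\nu(t_\nu+\rho_\nu\zeta)$ converges locally uniformly to a non-constant holomorphic map $\C\to\CP^D$. Combining them in the following way is standard.

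\begin{lemma}[Normality]\label{normal}
Let $U$ be a disk contained in $\{0<|t|<1\}$, and let $\ell_1,\ldots,\ell_{2D+1}$ be distinct positive integers. Consider the holomorphic maps $a=(a_0,\ldots,a_D):U\to\C^{D+1}$ for which none of the $2D+1$ functions $\sum_ja_j(t)t^{j\ell_i}$ has a zero in $U$. The associated maps $[a]:U\to\CP^D$ form a normal family.
\end{lemma}

\begin{proof}
If not, Zalcman's lemma gives a point $t_*\in U$ and a non-constant limit $g:\C\to\CP^D$. The numbers $t_*^{\ell_i}$ are distinct, so the hyperplanes $\{\sum_ja_jt_*^{j\ell_i}=0\}$ are in general position, by the Vandermonde determinant. By Hurwitz's theorem, each of them either contains the image of $g$ or is disjoint from it. Suppose that $k$ of them contain it. Then $k<D$, and $g$ takes values in their intersection, which is a copy of $\CP^{D-k}$. There it omits $2D+1-k\ge2(D-k)+1$ hyperplanes in general position. This contradicts the Picard theorem.
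\end{proof}

\subsection{Construction of the forest}

We now prove Theorem \ref{fill}. Let $U$ be a disk whose closure lies in $\{d^{-1/2}<|t|<1\}$. It suffices to show that the number of zeroes of $f_{G_n}$ in $U$ tends to infinity in probability. Suppose not. Then there are $K$ and $c>0$ such that
\begin{equation}\label{few}
\P(f_{G_n}\text{ has at most $K$ zeroes in }U)\ge c
\end{equation}
for infinitely many $n$, and we only consider these $n$. Let $r_0$ be the modulus of the centre of $U$, and set $L:=\lceil106/c\rceil$.

Fix a positive integer $\nu$ and put $k_\nu:=\lceil r_0^{-2\nu}\rceil$. Take six new vertices $p=(p_1,\ldots,p_6)$. From each of them draw one path of length $1$ and $k_\nu$ paths of length $\nu$. Let these $6(k_\nu+1)$ paths end at distinct hubs of size $m$, with $m$ chosen as in Proposition \ref{hubs}. Finally add one more hub $o_*$, of size $\lambda$. Call the resulting graph $G^*$. Let $R$ be its Green matrix, and let $R^\circ$ be the Green matrix when $o_*$ is grounded. For transcendental $t$, block inversion gives
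\begin{equation}\label{rankone}
R[p]=R^\circ[p]+ww^T
\end{equation}
for some $w=w(t)\in\C^6$. We have no bound on $w$, and will not need one.

To compute $R^\circ[p]$, eliminate everything except $p$ and the hubs of size $m$. What remains has the block form
$$ \begin{pmatrix}y_\nu(t)I&C_1\\ C_1^T&R_0^{-1}+C_2\end{pmatrix},\qquad y_\nu(t):=1+\tau(t)+k_\nu\tau(t^\nu). $$
Here $C_1,C_2$ depend only on $t$ and $\nu$, and $R_0$ is the Green matrix at these hubs before the paths are attached. Proposition \ref{hubs} says that $R_0$ tends to zero in probability in the iterated limit, and so the same is true of $(R_0^{-1}+C_2)^{-1}=R_0(I+C_2R_0)^{-1}$. Hence $R^\circ[p]$ tends to $y_\nu(t)^{-1}I$ in probability, for almost every $t\in U$.

We integrate over $U$, using the reverse Fatou lemma and Markov's inequality. This allows us to choose $J$, and then $\lambda$, so that for all large $n$ the following holds with probability at least $1-c/4$:
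\begin{equation}\label{close}
\|R^\circ[p]-y_\nu(t)^{-1}I\|\le2^{-\nu}\quad\text{for all $t\in U$ outside a set of area at most }2^{-\nu}.
\end{equation}

For $1\le\ell\le L$, let $G^*_\ell$ be obtained from $G^*$ by joining $p_1$ to $p_2$, $p_3$ to $p_4$, and $p_5$ to $p_6$, by new paths of lengths $\ell$, $3\ell$ and $9\ell$. Each $G^*_\ell$ is $G_n$ with a forest attached. Call $\ell$ \emph{good} if $f_{G^*_\ell}$ has at most $K$ zeroes in $U$. By \eqref{few} and Lemma \ref{tv}, each $\ell$ is good with probability at least $c-o(1)$. Therefore, with probability at least $c/2-o(1)$, there are at least $53$ good values of $\ell$.

For large $n$ this event meets the event \eqref{close}. So for each $\nu$ we can fix one deterministic graph $G^*$ that satisfies \eqref{close} and has $53$ good values of $\ell$. Let $P_\nu(t;s_1,s_2,s_3)$ be its polynomial from Lemma \ref{crit}. After passing to a subsequence, we may assume that the same $53$ values are good for every $\nu$.

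\subsection{Conclusion of the proof}

The substitution $(s_1,s_2,s_3)=(s,s^3,s^9)$ sends the $27$ possible monomials of $P_\nu$ bijectively to $1,s,\ldots,s^{26}$. By Lemma \ref{crit}(i), the resulting polynomial equals $f_{G^*_\ell}(t)$ at $s=t^\ell$. For the $53$ good values of $\ell$, these functions have at most $53K$ zeroes in $U$ altogether. Along a further subsequence, the zeroes accumulate at only finitely many points. So there is a disk $U'\subset U$, centred on the circle $|t|=r_0$, that contains none of them for large $\nu$.

We apply Lemma \ref{normal} with $D=26$. Along a subsequence, the coefficient vectors $[P_\nu(t;\cdot)]$ converge locally uniformly on $U'$ to a holomorphic map into $\CP^{26}$. After shrinking $U'$ about its centre, we may write this map as $[P(t;\cdot)]$, where the coefficients of $P$ are holomorphic and have no common zero.

We next find linear constraints on $P$. As $\nu\to\infty$, $y_\nu(t)$ tends to $1/(1-t^2)$ if $|t|<r_0$, and to infinity if $|t|>r_0$. By \eqref{rankone}, \eqref{close} and the Borel--Cantelli lemma, for almost every $t\in U'$ we have
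$$ R[p]-I=\gamma I+w_\nu w_\nu^T+\Delta_\nu,\qquad \Delta_\nu\to0,\qquad \gamma:=\begin{cases}-t^2&\text{if }|t|<r_0,\\ -1&\text{if }|t|>r_0.\end{cases} $$
Fix such a $t$, which we may take to be transcendental, and write $w=w_\nu$. By Lemma \ref{crit}(ii) and the formula for the determinant of a rank one update,
$$ \frac{P_\nu(t;s)}{f_{G^*}(t)}=\det\big(I-W(\gamma I+\Delta_\nu)\big)-w^T\operatorname{adj}\big(I-W(\gamma I+\Delta_\nu)\big)Ww. $$
Replacing $\Delta_\nu$ by zero changes the coefficients of this polynomial by $O(\|\Delta_\nu\|(1+\|w\|^2))$. With $b(s):=1-\gamma^2s^2$, the result of the replacement is
\begin{equation}\label{model}
\prod_{j=1}^3b(s_j)-\sum_{j=1}^3\Big(2w_{2j-1}w_{2j}\,s_j+\gamma(w_{2j-1}^2+w_{2j}^2)s_j^2\Big)\prod_{i\ne j}b(s_i).
\end{equation}
The coefficients of $1$, $s_j$ and $s_j^2$ in \eqref{model} are
$$ 1,\qquad -2w_{2j-1}w_{2j},\qquad -\gamma^2-\gamma(w_{2j-1}^2+w_{2j}^2). $$
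Since $\gamma\ne0$, the coefficient vector of \eqref{model} has norm $\gg1+\|w\|^2$. The replacement is therefore negligible in projective space. Every term of \eqref{model} contains at least two factors $b(s_i)$. We conclude that $P(t;\cdot)$ lies in the linear span of the products $g_1(s_1)g_2(s_2)g_3(s_3)$ of polynomials of degree at most two in which at least two of the $g_i$ equal $b$.

Now expand $P(t;\cdot)$ in the $27$ products formed from the basis
$$ s,\qquad 1-s^2,\qquad 1-t^4s^2 $$
of the polynomials of degree at most two. The coordinates in this expansion are holomorphic in $t\in U'$. If a product has fewer than two factors of the form $1-s_i^2$, then its coordinate vanishes for almost every $t\in U'$ with $|t|>r_0$, and so vanishes identically. If a product has fewer than two factors of the form $1-t^4s_i^2$, then its coordinate vanishes for almost every $t\in U'$ with $|t|<r_0$, and again vanishes identically. A product of three factors cannot have two of each kind. Hence $P$ is identically zero, which is a contradiction. This proves Theorem \ref{fill}. \qed

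\begin{thebibliography}{99}

\bibitem{ak} G. Aladro, S. Krantz, \emph{A criterion for normality in $\C^n$}, J. Math. Anal. Appl. \textbf{161} (1991), 1--8.

\bibitem{bass} H. Bass, \emph{The Ihara--Selberg zeta function of a tree lattice}, Internat. J. Math. \textbf{3} (1992), 717--797.

\bibitem{bjr} B. Bollob\'as, S. Janson, O. Riordan, \emph{The phase transition in inhomogeneous random graphs}, Random Structures Algorithms \textbf{31} (2007), 3--122.

\bibitem{blm} C. Bordenave, M. Lelarge, L. Massouli\'e, \emph{Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs}, Ann. Probab. \textbf{46} (2018), 1--71.

\bibitem{bz} C. Bordenave, Y. Zhu, \emph{A second eigenvalue lower bound for the directed configuration model}, arXiv:2611.07104.

\bibitem{cz} S. Coste, Y. Zhu, \emph{Eigenvalues of the non-backtracking operator detached from the bulk}, Random Matrices Theory Appl. \textbf{10} (2021), 2150028.

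\bibitem{cz2} S. Coste, Y. Zhu, \emph{The spectral edge of sparse directed Erd\H{o}s--R\'enyi graphs}, arXiv:2609.18369.

\bibitem{dct} L. Dall'Amico, R. Couillet, N. Tremblay, \emph{Revisiting the Bethe-Hessian: improved community detection in sparse heterogeneous graphs}, Advances in Neural Information Processing Systems \textbf{32} (2019).

\bibitem{erdos} P. Erd\H{o}s, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. \textbf{51} (1945), 898--902.

\bibitem{fuj} H. Fujimoto, \emph{Extensions of the big Picard's theorem}, T\^ohoku Math. J. \textbf{24} (1972), 415--422.

\bibitem{green} M. Green, \emph{Holomorphic maps into complex projective space omitting hyperplanes}, Trans. Amer. Math. Soc. \textbf{169} (1972), 89--103.

\bibitem{ks} M. Kotani, T. Sunada, \emph{Zeta functions of finite graphs}, J. Math. Sci. Univ. Tokyo \textbf{7} (2000), 7--25.

\bibitem{krz} F. Krzakala, C. Moore, E. Mossel, J. Neeman, A. Sly, L. Zdeborov\'a, P. Zhang, \emph{Spectral redemption in clustering sparse networks}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 20935--20940.

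\bibitem{mnv} R. Meka, O. Nguyen, V. Vu, \emph{Anti-concentration for polynomials of independent random variables}, Theory Comput. \textbf{12} (2016), article 11.

\bibitem{skz} A. Saade, F. Krzakala, L. Zdeborov\'a, \emph{Spectral density of the non-backtracking operator on random graphs}, Europhys. Lett. \textbf{107} (2014), 50005.

\bibitem{tao} T. Tao, \emph{Outliers in the spectrum of iid matrices with bounded rank perturbations}, Probab. Theory Related Fields \textbf{155} (2013), 231--263.

\bibitem{ww} K. Wang, P. M. Wood, \emph{Limiting empirical spectral distribution for the non-backtracking matrix of an Erd\H{o}s--R\'enyi random graph}, Combin. Probab. Comput. \textbf{32} (2023), 956--973.

\bibitem{zal} L. Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly \textbf{82} (1975), 813--817.

\end{thebibliography}

\end{document}
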